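\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Aop}{\mathbb{A}}
\newcommand{\Bop}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title[Sharp $L^\infty$-truncation of $\A$-free fields]{Sharp $L^\infty$-truncation of $\A$-free fields and the constant rank condition}
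\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A$ be a homogeneous differential operator of constant rank on $\R^N$, and let $K$ be compact and convex. We show that an $\A$-free field $u$ can be changed into an $\A$-free field with values in the $\delta$-neighbourhood of $K$, at a cost of order $\delta^{-N-1}\int\dist(u,K)$ both in $L^1$ and in measure. The exponent $N+1$ is optimal, already for gradients. This extends Schiffer's truncation of closed differential forms to all operators of constant rank, with a constant arbitrarily close to $1$ in the $L^\infty$ bound. Conversely, truncation along the level sets of the maximal function is possible only if $\A$ has the same integrable solutions as an operator of constant rank. For an explicit first order operator on $\R^4$, even truncation in measure fails.
\end{abstract}
\maketitle

\section{Introduction}

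Let $\A=\sum_{|\alpha|=m}A_\alpha\partial^\alpha$, $m\ge1$, be a differential operator with constant real coefficients, acting on maps $u\colon\R^N\to\R^d$. We call $u$ \emph{$\A$-free} if $\A u=0$ in the sense of distributions. Suppose that $\A$-free fields $u_n\in L^1$ satisfy
\begin{equation}\label{eq:almost}
\int_{\{|u_n|>L\}}|u_n|\dd x\longrightarrow0
\end{equation}
for some $L>0$. Are there $\A$-free fields $v_n$ with $\|v_n\|_{L^\infty}\le CL$ and $u_n-v_n\to0$ in $L^1$, or at least in measure? \textsc{Schiffer} \cite{Sch} poses this question for general first order operators. Following him, we say that $\A$ has property (ZL) if the $L^1$ version holds on the torus $T_N$.

For $\A=\curl$ the answer is positive by a lemma of \textsc{Zhang} \cite{Zhang}, which rests on the Lipschitz truncation of \textsc{Liu} \cite{Liu} and \textsc{Acerbi--Fusco} \cite{AF}. The main theorem of \cite{Sch} treats the exterior derivative: a closed form $u\in L^1$ admits a closed modification $v$ with
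\begin{equation}\label{eq:schiffer}
\|v\|_{L^\infty}\le C_1L,\qquad \|u-v\|_{L^1}+L\,|\{u\ne v\}|\le C_2\int_{\{|u|>L\}}|u|\dd x .
\end{equation}
\textsc{Behn, Gmeineder} and \textsc{Schiffer} \cite{BGS} proved \eqref{eq:schiffer} for divergence-free symmetric $3\times3$ matrix fields. They conjectured it for every operator in an exact complex of operators of constant rank over $\mathbb C$ that starts with a $\mathbb C$-elliptic one. A truncation property also appears as a hypothesis in \cite{Sch2}. A bound on $\|u-v\|_{L^1}$ alone, with an unspecified $C_1$, is a $K$-closedness statement in the sense of interpolation theory. For results of that kind see \textsc{Bourgain} \cite{Bou} and \cite{BCS}; they give no control of the set $\{u\neq v\}$.

A second line of work concerns the constant $C_1$. \textsc{M\"uller} \cite{Mul} showed that a gradient can be moved into the $\delta$-neighbourhood of a compact convex set $K$ by changing it on a set of measure $O(\delta^{-N-1})\int\dist(u,K)$. \textsc{Gallenm\"uller} \cite{Gal} extended this to fields $\B w$ with $\B$ of order $l\le2$, assuming an a priori bound on $\|D^lw\|_{L^\infty}$.

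We prove a theorem of this sharp type for every operator of \emph{constant rank}. This means that the rank of the symbol $\Aop(\xi)=\sum A_\alpha\xi^\alpha$ is the same for all real $\xi\ne0$. Below, $M$ is the Hardy--Littlewood maximal operator.

\begin{thm}[$L^\infty$-truncation of $\A$-free fields]\label{thm:main}
Let $\A$ have constant rank and let $\Omega=\R^N$ or $\Omega=T_N$. There is $C=C(\A)$ with the following property. Let $K\subset\R^d$ be nonempty, compact and convex, let $\delta>0$, and put $\kappa=1+\diam K/\delta$. If $u\in L^1_{\rm loc}(\Omega,\R^d)$ is $\A$-free and $f:=\dist(u,K)\in L^1(\Omega)$, then there is an $\A$-free field $v$ such that
\begin{enumerate}[i)]
\item $\dist(v,K)\le\delta$ a.e.;
\item $v=u$ a.e.\ on $\{Mf\le C^{-1}\kappa^{-N}\delta\}$, and $|\{u\ne v\}|\le C\kappa^N\delta^{-1}\|f\|_{L^1}$;
\item $\|u-v\|_{L^1}\le C\kappa^{N+1}\|f\|_{L^1}$.
\end{enumerate}
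\end{thm}

Taking for $K$ the ball of radius $L$ and $\delta=\theta L$ gives the following.

\begin{coro}\label{cor:ball}
Let $\A$ have constant rank, $L>0$ and $0<\theta\le1$. For every $\A$-free $u\in L^1(\Omega,\R^d)$ there is an $\A$-free $v$ with
\[
\|v\|_{L^\infty}\le(1+\theta)L,\qquad \|u-v\|_{L^1}+L\,|\{u\ne v\}|\le \frac{C(\A)}{\theta^{N+1}}\int_\Omega(|u|-L)_+\dd x .
\]
\end{coro}

Thus \eqref{eq:schiffer} holds for all operators of constant rank and with any $C_1>1$. This proves the conjecture of \cite{BGS}, and shows that no condition at complex frequencies is needed. The value $C_1=1$ is not admissible, even for closed $1$-forms (Example \ref{ex:one}). Moreover, the dependence on $\delta$ in Theorem \ref{thm:main}, and in M\"uller's estimate, is the best possible.

\begin{thm}[Optimality of the exponent]\label{thm:rate}
Let $N\ge2$. There are $c,C>0$ such that for every small $\delta>0$ there exist a compact convex set $K\subset\R^{(3N+1)\times N}$ with $\diam K\le C$ and a bounded gradient field $u\colon\R^N\to\R^{(3N+1)\times N}$ with the following properties. We have $\int\dist(u,K)\le C\delta$, and every gradient field $v$ with $\dist(v,K)\le\delta$ a.e.\ satisfies
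\[
\|u-v\|_{L^1}\ge c\,\delta^{-N},\qquad |\{u\ne v\}|\ge c\,\delta^{-N}.
\]
\end{thm}

It remains to ask whether constant rank is needed. Integrable solutions on $\R^N$ are determined by $\ker\Aop(\xi)$ for almost every $\xi$. Up to this ambiguity, the condition is necessary for truncation along level sets of the maximal function.

\begin{thm}[Necessity of constant rank]\label{thm:iff}
For any $\A$, the following are equivalent.
\begin{enumerate}[a)]
\item There is a homogeneous operator $\A'$ of constant rank with $\ker\Aop'(\xi)=\ker\Aop(\xi)$ for a.e.\ $\xi\in\R^N$.
\item There is $C>0$ such that for every $\A$-free $u\in L^1(\R^N,\R^d)$ and every $\lambda>0$ there is an $\A$-free $v$ with $\|v\|_{L^\infty}\le C\lambda$ and $v=u$ a.e.\ on $\{Mu\le\lambda\}$.
\end{enumerate}
\end{thm}

Without constant rank, even the weakest form of the opening question can have a negative answer, both on $\R^N$ and on $T_N$.

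\begin{thm}[Failure of (ZL)]\label{thm:fail}
Let $N=4$, $d=3$ and
\begin{equation}\label{eq:badA}
\A u=(\partial_1u^1+\partial_2u^2,\ \partial_2u^1+\partial_3u^2+\partial_4u^3).
\end{equation}
There are $\A$-free fields $u_n\in C_c^\infty((0,1)^4,\R^3)$ satisfying \eqref{eq:almost} with $L=3$ and the following property. If $v_n$ is $\A$-free in $(0,1)^4$ and $\sup_n\|v_n\|_{L^\infty}<\infty$, then $u_n-v_n$ does not tend to zero in measure.
\end{thm}

We do not determine the best rate for one fixed set $K$, such as a Euclidean ball. Nor do we classify the operators without constant rank that retain the weak property (ZL).

The proof of Theorem \ref{thm:main} works with a potential of $u$, as in \cite{CMO,BGS}, and mollifies at a variable scale, as in \cite{Mul,Gal}. The known obstacle is that the top order derivatives of the potential are singular integrals of $u$, which are bounded neither on $L^1$ nor on $L^\infty$. We avoid estimating them. We take a separate potential for each dyadic frequency block of $u$, and cut it off at a distance from the good set proportional to its wavelength. At any given point only one of these cut-offs is in transition. The error is therefore a single convolution of $u$ with an integrable kernel.

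As applications, the $\A$-quasiconvex hull of a compact set does not depend on the growth exponent, and the classification of $\A$-$\infty$-Young measures in \cite{Sch} becomes unconditional for first order operators of constant rank.

Section \ref{sec:prelim} provides the potential and the kernels. Section \ref{sec:whitney} contains the extension theorem, from which Theorem \ref{thm:main} is deduced in Section \ref{sec:trunc}. Theorem \ref{thm:rate} is proved in Section \ref{sec:rate}, and Theorems \ref{thm:iff} and \ref{thm:fail} in Section \ref{sec:noncr}. The applications are in Section \ref{sec:appl}.

\section{Preliminary results}\label{sec:prelim}

\subsection{Notation}
Functions on $T_N$ are regarded as $\Z^N$-periodic functions on $\R^N$. We write $\hat G(\xi)=\int G(x)e^{-ix\cdot\xi}\dd x$ and $G_t=t^{-N}G(\cdot/t)$. Unless stated otherwise, constants $C$ depend only on $\A$. We assume $\A\ne0$, since all statements are trivial for $\A=0$.

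\subsection{A potential}
The next lemma is a form of \textsc{Rai\c{t}\u{a}}'s construction \cite{Rai}.

\begin{lemma}\label{lem:pot}
Let $\A$ have constant rank. There are a scalar polynomial $a$ and a matrix polynomial $\Bop$, homogeneous of the same even degree $k\geq2$, such that for $\xi\neq0$ we have $a(\xi)>0$ and $\Bop(\xi)/a(\xi)$ is the orthogonal projection onto $\ker\Aop(\xi)$. The operator $\B=\Bop(\partial)$ satisfies $\A\B=0$, and $\B\psi=a(\partial)\psi$ for every $\A$-free $\psi$.
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_\rho$ be the nonzero eigenvalues of $H(\xi)=\Aop(\xi)^T\Aop(\xi)$. Their elementary symmetric functions $\sigma_j$ are, up to sign, coefficients of the characteristic polynomial of $H$. Hence they are homogeneous polynomials in $\xi$ of degree $2mj$. Put
\[
a=\sigma_\rho=\lambda_1\cdots\lambda_\rho,\qquad \Bop=\prod_{i=1}^\rho(\lambda_i\,{\rm Id}-H)=\sum_{j=0}^\rho(-1)^j\sigma_{\rho-j}H^j .
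\]
Then $\Bop$ acts as $a$ on $\ker H=\ker\Aop$ and vanishes on the other eigenspaces. In particular $\Aop\Bop=0$. The last sum shows that $a\,{\rm Id}-\Bop=Q\Aop$ for a matrix polynomial $Q$.
\end{proof}

\subsection{The maximal function and two kernels}
Let
\[
M_tf(x)=\sup_{r>t}\fint_{B_r(x)}|f|\dd y,\qquad M=M_0 .
\]
The function $Mf$ is lower semicontinuous, $|f|\le Mf$ a.e., and $|\{Mf>\lambda\}|\le C\lambda^{-1}\|f\|_{L^1}$, on $\R^N$ as well as on $T_N$ (see \cite{Stein}). For a kernel $G$ we write $[G]\le s$ if there are $s_n\ge0$ with $\sum_n s_n\le s$ and
\[
|G(x)|\le\sum_{n\ge0}s_n\,2^{-nN}(1+2^{-n}|x|)^{-N-1}.
\]
Splitting into dyadic annuli shows that in this case
\begin{equation}\label{eq:conv}
|G_t*f(x)|\le C\,s\,M_tf(x).
\end{equation}

Fix an even function $\gamma\in C_c^\infty(B_1)$ with $\gamma\ge0$ and $\int\gamma=1$. Convolution with $\gamma$ respects convex sets. In order to invert $a(\partial)$, however, we need a mollifier whose Fourier transform equals $1$ near the origin. A small perturbation of $\gamma$ achieves this.

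\begin{lemma}\label{lem:kernel}
For every $\Lambda\ge1$ there are real Schwartz functions $\phi,\Psi$ with $\int\phi=1$, $a(\partial)\Psi=\phi_{1/2}-\phi$, and
\[
[\phi-\gamma]\le C\Lambda^{-1},\qquad [\partial^\alpha\Psi]\le C\Lambda^{k-1-|\alpha|}\quad\text{for }|\alpha|\le k-1 .
\]
\end{lemma}

\begin{proof}
Choose $\beta$ such that $\hat\beta\in C_c^\infty(B_2)$ is real, even and equal to $1$ on $B_1$. Put $\phi=\gamma+\beta_\Lambda-\beta_\Lambda*\gamma$. By the mean value theorem,
\[
|\phi-\gamma|(x)\le C\Lambda^{-N-1}(1+|x|/\Lambda)^{-N-1},
\]
which is the first bound.

We have $1-\hat\phi=(1-\hat\gamma)(1-\hat\beta(\Lambda\,\cdot))$. Hence $h(\xi):=\hat\phi(\xi/2)-\hat\phi(\xi)$ vanishes for $|\xi|\le1/\Lambda$ and equals $\hat\gamma(\xi/2)-\hat\gamma(\xi)$ for $|\xi|\ge4$. Since $1-\hat\gamma$ vanishes to second order at $0$, we obtain for all multi-indices $\mu$, uniformly in $\Lambda$,
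\[
|\partial^\mu h(\xi)|\le C_\mu|\xi|^{-|\mu|}\min\{|\xi|^2,|\xi|^{-N-1}\}.
\]
Define $\Psi$ by $\hat\Psi(\xi)=h(\xi)/a(i\xi)$. Using a smooth dyadic partition of unity, split $\partial^\alpha\Psi$ into pieces with frequencies $|\xi|\sim2^{-n}$, $n\in\Z$. Only indices with $2^n\le 2\Lambda$ occur. By integration by parts, the $n$-th piece is bounded by
\[
C\min\{2^{-2n},2^{n(N+1)}\}\,2^{n(k-|\alpha|)}\cdot2^{-nN}(1+2^{-n}|x|)^{-N-1}.
\]
The terms with $n<0$ add up to at most $C(1+|x|)^{-N-1}$. For $n\ge0$ the coefficients add up to $C\sum_{1\le2^n\le2\Lambda}2^{-n}2^{n(k-1-|\alpha|)}\le C\Lambda^{k-1-|\alpha|}$.
\end{proof}

\section{A Whitney-type extension theorem}\label{sec:whitney}

\begin{thm}\label{thm:ext}
Let $\A$ have constant rank. There is $C_0\ge1$ with the following property. Let $u\in L^1_{\rm loc}(\R^N,\R^d)$ be $\A$-free, let $K$ be nonempty, compact and convex, and put $f=\dist(u,K)$. Let $X\subset\R^N$ be nonempty and closed, with $Mf\le\lambda$ on $X$. Then for every $\Lambda\ge1$ there is an $\A$-free field $v$ with $v=u$ on $X$ and
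\begin{equation}\label{eq:ext}
\dist(v,K)\le C_0\big(\Lambda^{-1}\diam K+\Lambda^N\lambda\big)\quad\text{a.e.}
\end{equation}
If $u$ and $X$ are periodic, so is $v$.
\end{thm}

We first define $v$, then prove \eqref{eq:ext}, and finally show that $\A v=0$. Constants are $\A$-free, so we may assume $0\in K$. Then $|u|\le D+f$, where $D=\diam K$. Since $X\ne\emptyset$, we have $\int_{B_r}|u|=O(r^N)$ as $r\to\infty$, and we may convolve $u$ with Schwartz functions. For $j\in\Z$ let
\[
t_j=2^{-j},\qquad u_j=\phi_{t_j}*u,\qquad\psi_j=t_j^k\,\Psi_{t_j}*u ,
\]
with $\phi$ and $\Psi$ from Lemma \ref{lem:kernel}. These fields are smooth and $\A$-free, and $u_j\to u$ in $L^1_{\rm loc}$ as $j\to\infty$. By Lemma \ref{lem:pot},
\begin{equation}\label{eq:block}
\B\psi_j=a(\partial)\psi_j=u_{j+1}-u_j .
\end{equation}

Let $\varrho=\dist(\cdot,X)$, and let $\chi_j$ be the convolution of $\gamma_{\Lambda t_j/2}$ with the indicator function of $\{\varrho>\frac32\Lambda t_j\}$. Then $0\le\chi_j\le1$ and $|\partial^\alpha\chi_j|\le C_\alpha(\Lambda t_j)^{-|\alpha|}$. Moreover, $\chi_j$ vanishes to infinite order on $\{\varrho\le\Lambda t_j\}$, and $1-\chi_j$ vanishes to infinite order on $\{\varrho\ge2\Lambda t_j\}$. The layers
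\[
U_j=\{\Lambda t_j<\varrho\le2\Lambda t_j\},\qquad j\in\Z,
\]
form a partition of $\R^N\setminus X$. Put $R_j=\B(\chi_j\psi_j)-\chi_j\B\psi_j$ and define
\begin{equation}\label{eq:vdef}
v=\begin{cases}u&\text{on }X,\\ \chi_ju_j+(1-\chi_j)u_{j+1}-R_j&\text{on }U_j .\end{cases}
\end{equation}
This definition preserves periodicity.

\begin{lemma}\label{lem:bound}
The field $v$ satisfies \eqref{eq:ext}.
\end{lemma}

\begin{proof}
Almost everywhere on $X$ we have $f\le Mf\le\lambda$. Let $x\in U_j$, and choose $y\in X$ with $|x-y|\le4\Lambda t_{j+1}$. For $r\ge t_{j+1}$ we have $B_r(x)\subset B_{5\Lambda r}(y)$. Hence
\[
M_{t_{j+1}}f(x)\le\mu:=(5\Lambda)^N\lambda,\qquad M_{t_{j+1}}u(x)\le D+\mu .
\]
For $i\in\{j,j+1\}$, Jensen's inequality, \eqref{eq:conv} and Lemma \ref{lem:kernel} give
\[
\dist(u_i(x),K)\le\gamma_{t_i}*f(x)+|(\phi-\gamma)_{t_i}*u(x)|\le C\mu+C\Lambda^{-1}(D+\mu).
\]
By convexity, the same bound holds for $\chi_ju_j+(1-\chi_j)u_{j+1}$.

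By the Leibniz rule, $R_j$ is a sum of products of a derivative of $\chi_j$ of order $k-|\alpha|$ with $\partial^\alpha\psi_j=t_j^{k-|\alpha|}(\partial^\alpha\Psi)_{t_j}*u$, where $|\alpha|\le k-1$. Therefore
\[
|R_j(x)|\le C\sum_{|\alpha|\le k-1}(\Lambda t_j)^{|\alpha|-k}\,t_j^{k-|\alpha|}\,\Lambda^{k-1-|\alpha|}(D+\mu)\le C\Lambda^{-1}(D+\mu).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:free}
The field $v$ is $\A$-free.
\end{lemma}

\begin{proof}
For $n\in\Z$ let $w_n=\sum_{i<n}\B(\chi_i\psi_i)$. The sum is locally finite because $\varrho$ is locally bounded. Thus $w_n$ is smooth and $\A w_n=0$.

At points of $U_j$, the function $\chi_i$ vanishes to infinite order if $i<j$, and $1-\chi_i$ does so if $i>j$. Hence $w_n=0$ on $X$ and on every $U_j$ with $j\ge n$. On $U_j$ with $j<n$, \eqref{eq:block} gives
\[
w_n=\chi_j(u_{j+1}-u_j)+R_j+\sum_{j<i<n}(u_{i+1}-u_i)=u_n-v .
\]
So $w_n=1_{\{\varrho>\Lambda t_{n-1}\}}(u_n-v)$. Since $v$ is bounded and $u_n\to u$ in $L^1_{\rm loc}$, we obtain $w_n\to1_{\R^N\setminus X}(u-v)=u-v$ in $L^1_{\rm loc}$. Consequently $\A(u-v)=0$.
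\end{proof}

Lemmas \ref{lem:bound} and \ref{lem:free} prove Theorem \ref{thm:ext}.

\section{$L^\infty$-truncation}\label{sec:trunc}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put
\[
\Lambda=1+\frac{2C_0\diam K}{\delta},\qquad\lambda=\frac{\delta}{2C_0\Lambda^N},\qquad X=\{Mf\le\lambda\}.
\]
Then $X$ is closed and $\kappa\le\Lambda\le2C_0\kappa$. If $X\ne\emptyset$, let $v$ be given by Theorem \ref{thm:ext}. If $X=\emptyset$, which can happen only on the torus, let $v$ be a constant in $K$. In both cases i) holds and $v=u$ on $X$. The weak type inequality gives
\[
|\Omega\setminus X|\le C\lambda^{-1}\|f\|_{L^1}\le C\kappa^N\delta^{-1}\|f\|_{L^1},
\]
which proves ii). Finally, $|u-v|\le f+\diam K+\delta=f+\kappa\delta$. Integrating this over $\Omega\setminus X$ gives iii).
\end{proof}

\begin{rem}
If instead $f\in L^p$ with $1<p<\infty$, the same construction and the $L^p$ bound for $M$ give $\|u-v\|_{L^p}\le C_p\kappa^{N+1}\|f\|_{L^p}$ and $|\{u\ne v\}|\le C_p(\kappa^N/\delta)^p\|f\|_{L^p}^p$.
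\end{rem}

\section{Optimality of the estimates}\label{sec:rate}

We first show that \eqref{eq:schiffer} fails with $C_1=1$.

\begin{ex}\label{ex:one}
Let $N=2$, $T\ge2$, $h=1/T$ and $p=(T,0)$. Put
\[
F(x)=x_1+\min\{1,(x_1/h)_+\}\,\big(T+h-x_1-|x-p|\big)_+ .
\]
For $x_1\ge h$ we have $F=\max\{x_1,T+h-|x-p|\}$. Thus $|\nabla F|\le1$ outside the rectangle $(0,h)\times(-2,2)$, and $|\nabla F|\le4$ inside it. Let $F_0$ be obtained by clipping $F$ between $\pm(3T-|x|)_+$. Then $u=\nabla F_0\in L^1$ and $\int_{\{|u|>1\}}|u|\le16h$. Moreover, $F_0(t,0)-F_0(-t,0)=2t+h$ for $1\le t\le T$.

Let $v$ be a gradient with $|v|\le1$ and $u-v\in L^1$. By Sobolev's inequality, $u-v=\nabla q$ for a Lipschitz function $q\in L^2(\R^2)$. As $F_0-q$ is $1$-Lipschitz, $q(t,0)-q(-t,0)\ge h$ for $1\le t\le T$. Also $|q(t,0)|\le\int|\partial_2q(t,s)|\dd s$ for a.e.\ $t\in\R$. Hence $\|u-v\|_{L^1}\ge h(T-1)\ge\frac12$, while $h$ is arbitrarily small.
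\end{ex}

The example for Theorem \ref{thm:rate} has three levels. At the bottom are ridge functions, which can only be changed along whole slabs of width about $1/\delta$. Correlations of these functions determine further components on a single unit cube. There, these components produce a defect of size $\delta$ that cannot be removed locally.

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\eps\le1/(20N)$ be a small constant, to be chosen depending only on $N$, and let $R=\lfloor\eps/\delta\rfloor$. We take $\delta$ so small that $R$ is large in terms of $\eps$; in particular $1/R\le\eps$. Note that $\delta R\le\eps$. Constants implicit in $O(\cdot)$ depend only on $N$.

\emph{Step 1: A correlation function.} There are signs $g_n\in\{\pm1\}$ for $-R\le n<0$ such that, with $g_n=0$ for all other $n\in\Z$, the sums $S_n(h)=\sum_{j<n}g_jg_{j+h}$ satisfy
\[
|S_n(h)|\le\eps R\qquad\text{for all }n\in\Z,\ h\in\Z\setminus\{0\}.
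\]
Indeed, choose the signs at random. For fixed $h\ne0$ the nonzero products $g_jg_{j+h}$ are independent random signs. By Hoeffding's inequality, each of the $O(R^2)$ nontrivial conditions fails with probability at most $2e^{-\eps^2R/2}$.

Let $g=g_n$ on $[n,n+1)$, let $G$ be a primitive of $g$, and define the Lipschitz function
\[
\chi(p,t)=(1-|p|)_+-\frac2R\int_{-\infty}^tg(s)g(s+p)\dd s .
\]
For $t\in(n,n+1)$ and $p\in(h,h+1)$, the $p$-derivative of the integral is
\[
S_n(h+1)-S_n(h)+g_n\big(g(t+p)-g(n+p)\big).
\]
Moreover, $S_n(0)/R$ differs by at most $1/R$ from $\tau(t):=\min\{1,(1+t/R)_+\}$. Therefore
\begin{equation}\label{eq:chi}
\big|\partial_p\chi(p,t)-\sgn(p)\,1_{\{|p|<1\}}\,(2\tau(t)-1)\big|\le10\eps\quad\text{a.e.}
\end{equation}

\emph{Step 2: The field and the set.} For $i\in\{1,\dots,N\}$ let $i'=i+1$ modulo $N$. Let $u$ be the gradient of the map with the $3N+1$ components
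\[
a_i=G(x_{i'}),\qquad b_i=G(x_{i'}+x_i),\qquad w_i=\chi(x_i,x_{i'}),\qquad z=0 .
\]
Let $\Delta=\conv\{(\sigma,\sigma',\sigma\sigma'):\sigma,\sigma'=\pm1\}\subset\R^3$. Let $K$ consist of the matrices whose corresponding rows are
\[
\alpha_ie_{i'},\qquad\beta_i(e_{i'}+e_i),\qquad\psi_ie_i-\tfrac2R\mu_ie_{i'},\qquad\tfrac sRe_2 ,
\]
where
\begin{equation}\label{eq:K}
(\alpha_i,\beta_i,\mu_i)\in\Delta,\qquad|\psi_i|\le1+10\eps,\qquad\sum_{i=1}^N\psi_i-N+\tfrac12\le s\le\psi_1+1+10\eps .
\end{equation}
This is a compact convex set of diameter $O(1)$.

The matrix $u(x)$ has this form, with $\alpha_i=g(x_{i'})$, $\beta_i=g(x_{i'}+x_i)$, $\mu_i=\alpha_i\beta_i$, $\psi_i=\partial_iw_i$ and $s=0$. By \eqref{eq:chi}, all conditions in \eqref{eq:K} hold except possibly the lower bound on $s$. If $|x_i|>1$ for some $i$, then $\sum_j\psi_j\le N-1+10N\eps$, so this bound holds as well. On $[-1,1]^N$ all conditions hold once $s$ is replaced by $\psi_1+1+10\eps$. Hence $\int\dist(u,K)\le3\cdot2^N/R\le C\delta$.

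Let $v$ be a gradient with $\dist(v,K)\le\delta$. We claim that $\|u-v\|_{L^1}\ge\eps R^N$. Since $|u-v|=O(1)$, this implies both assertions. Suppose that the claim is false. After mollification we may assume that $v$ is smooth, $\dist(v,K)\le\delta$ everywhere, and $\|u-v\|_{L^1(B_{3R})}\le\eps R^N$. Denote the components of a potential of $v$ by $\tilde a_i,\tilde b_i,\tilde w_i,\tilde z$. Denote the parameters of the point of $K$ nearest to $v(x)$ by $\tilde\alpha_i,\tilde\beta_i,\tilde\mu_i,\tilde\psi_i,\tilde s$.

\emph{Step 3: Rigidity of the ridge functions.} Fix $i$ and write $e=e_{i'}$. We show that for every $x\in[-1,1]^N$,
\begin{equation}\label{eq:ridge}
\int_{-R}^0\big(|\tilde\alpha_i-\alpha_i|+|\tilde\beta_i-\beta_i|\big)(x+te)\dd t=O(\eps R).
\end{equation}
We treat $\beta_i$, with $\nu=e_{i'}+e_i$. The argument for $\alpha_i$ is the same, with $\nu=e_{i'}$. The function $\eta=\tilde b_i-b_i$ satisfies $|\eta(x'+y)-\eta(x')|\le\delta|y|$ for all $x'$ and all $y\perp\nu$. Up to a set of length $O(1)$, the interval $[-R,0]$ is a disjoint union of unit intervals $I$ on which $\beta_i(x+te)$ is constantly $1$ or constantly $-1$. Since $|\tilde\beta_i|\le1$, the difference $\tilde\beta_i-\beta_i$ does not change sign on $I$. So for $y\perp\nu$ with $|y|\le R$,
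\begin{align*}
\int_I|\tilde\beta_i-\beta_i|(x+te)\dd t&\le\Big|\int_I\partial_e\eta(x+te)\dd t\Big|+\delta\\
&\le\int_I|u-v|(x+y+te)\dd t+2\delta R+\delta .
\end{align*}
Summing over $I$ and averaging over $y$ gives the bound
\[
O(R^{1-N})\|u-v\|_{L^1(B_{3R})}+O(\delta R^2)+O(1)=O(\eps R).
\]

\emph{Step 4: Rigidity of the correlations.} If $\alpha,\beta\in\{\pm1\}$ and $(\tilde\alpha,\tilde\beta,\tilde\mu)\in\Delta$, then
\[
|\tilde\mu-\alpha\beta|\le|\tilde\alpha-\alpha|+|\tilde\beta-\beta| ,
\]
because both sides are affine on $\Delta$ and the inequality holds at the vertices. By \eqref{eq:ridge}, $\int_{-R}^0|\tilde\mu_i-\mu_i|(x+te)\dd t=O(\eps R)$. As $\partial_e(\tilde w_i-w_i)=-\frac2R(\tilde\mu_i-\mu_i)+O(\delta)$, it follows that
\[
(\tilde w_i-w_i)(x)=(\tilde w_i-w_i)(x-Re)+O(\eps)\qquad\text{for }x\in[-1,1]^N .
\]
Let $Q$ be one of the cubes $Q^+=(0,1)^N$ and $Q^-=Q^+-e_1$, and let $\sigma$ be the sign of $x_i$ on $Q$. Integrating over the two faces of $Q$ orthogonal to $e_i$ gives
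\[
\int_Q\partial_i\tilde w_i=\int_Q\partial_iw_i-\int_{Q-Re}\partial_iw_i+\int_{Q-Re}\partial_i\tilde w_i+O(\eps).
\]
By \eqref{eq:chi}, $\sigma\partial_iw_i=1+O(\eps)$ on $Q$ and $\sigma\partial_iw_i=-1+O(\eps)$ on $Q-Re$. By \eqref{eq:K}, $\sigma\partial_i\tilde w_i\ge-1-O(\eps)$ everywhere. We conclude that
\begin{equation}\label{eq:psi}
\sigma\int_Q\tilde\psi_i\ge1-O(\eps).
\end{equation}

\emph{Step 5: The contradiction.} By \eqref{eq:psi} and the two bounds on $s$ in \eqref{eq:K},
\[
\int_{Q^+}\tilde s\ge\tfrac12-O(\eps),\qquad\int_{Q^-}\tilde s\le O(\eps).
\]
On the other hand, $|\partial_1\tilde z|\le\delta$. Integrating over the faces orthogonal to $e_2$ gives $|\int_{Q^+}\partial_2\tilde z-\int_{Q^-}\partial_2\tilde z|\le2\delta$. Since $|\tilde s-R\,\partial_2\tilde z|\le\delta R$, the two integrals of $\tilde s$ differ by at most $4\delta R\le4\eps$. This is impossible if $\eps=\eps(N)$ is small enough.
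\end{proof}

\section{Operators without constant rank}\label{sec:noncr}

\subsection{Necessity of constant rank}
We use the module of polynomial syzygies of $\Aop$. Its relation to the constant rank condition is studied in \cite{HNR}.

\begin{proof}[Proof of Theorem \ref{thm:iff}]
Assume a). By the Fourier transform, an integrable field is $\A$-free if and only if it is $\A'$-free. So b) follows from Theorem \ref{thm:main} for $\A'$, with $K=\{0\}$ and $\delta=C\lambda$.

Assume b). Let $r$ be the minimal dimension of $\ker\Aop(\xi)$, and let $\mathcal R$ be the open cone on which it is attained. Its complement is a proper algebraic set. We may assume $N\ge2$ and $r\ge1$: for $N=1$ the operator has constant rank, and for $r=0$ we take $\A'=\nabla$. By the formula in the proof of Lemma \ref{lem:pot}, the orthogonal projection $P(\xi)$ onto $\ker\Aop(\xi)$ is rational, smooth, even and $0$-homogeneous on $\mathcal R$.

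\emph{Step 1: Syzygies.} Let $p_1,\dots,p_J$ be homogeneous generators of the module $\{p\in\R[\xi]^d:\Aop p=0\}$, and let $E(\xi)\subset\ker\Aop(\xi)$ be the span of the vectors $p_j(\xi)$. Since $\mathcal R$ is dense, $\dim E(\xi)\le r$ for all $\xi$.

It suffices to show that $\dim E(\xi)=r$ for all $\xi\ne0$. Indeed, multiply each $p_j$ by all monomials of a suitable degree. This gives a homogeneous matrix polynomial $\mathbb G$ of positive degree with image $E(\xi)$ for $\xi\neq0$. If $\mathbb G$ has constant rank $r$, then Lemma \ref{lem:pot} applied to $\mathbb G^T$ gives a homogeneous matrix polynomial $\Aop'$ with kernel $E(\xi)$ for $\xi\ne0$. On $\mathcal R$ this kernel equals $\ker\Aop(\xi)$.

We shall use the following fact: if $w\in L^1$ is $\A$-free and has compact support, then
\begin{equation}\label{eq:flat}
\hat w(\xi)\in E(\xi)+iE(\xi)\qquad\text{for all }\xi\in\R^N .
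\end{equation}
To see this, note that the Taylor series of $\hat w$ at a point is annihilated by $\Aop$. The ring of formal power series at that point is flat over the polynomial ring \cite[Theorem 8.8]{Mat}. Hence this series is a combination of the $p_j$ with power series coefficients.

\emph{Step 2: A two-dimensional solution.} Suppose that $\dim E(\xi_0)<r$ for some unit vector $\xi_0$. After a rotation, $\xi_0=e_1$ and the plane $\Pi=\R^2\times\{0\}$ meets $\mathcal R$. Then $\mathcal R$ contains all but finitely many directions in $\Pi$. A bounded rational function of one real variable has no real poles. Therefore $P|_{\Pi\cap\mathcal R}$ extends to a smooth map $P_\Pi$ on $\Pi\setminus\{0\}$, whose values are orthogonal projections of rank $r$. Choose $\ell\perp E(e_1)$ with $P_\Pi(e_1)\ell\ne0$.

Let $b\in C_c^\infty(\R^2\setminus\{0\})$ be even and nonnegative, with $b(e_1)>0$. Define a real Schwartz field $U$ on $\R^2$ by $\hat U=bP_\Pi\ell$. With $h(t)=e^{-t^2}$,
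\begin{equation}\label{eq:I}
\int_{\R^2}\ell\cdot U(x')\,h(x_1)\dd x'=\frac{|P_\Pi(e_1)\ell|^2}{2\pi}\int_\R b(t,0)\,\hat h(t)\dd t>0 .
\end{equation}

\emph{Step 3: Integrable solutions close to $U$.} Write $x=(x',x'')\in\R^2\times\R^{N-2}$; for $N=2$ the variable $x''$ is omitted. Let $\vartheta\in C_c^\infty(B_1)$ be an even function on $\R^{N-2}$ with integral $1$, and put $U_n(x)=U(x')\vartheta(x''/n)$. Choose even functions $\zeta_n\in C_c^\infty(\mathcal R,[0,1])$ with $\|(1-\zeta_n)\hat U_n\|_{L^1}\le1/n$. Define real $\A$-free Schwartz fields $u_n$ by $\hat u_n=\zeta_nP\hat U_n$. Then
\[
\|\hat u_n-\hat U_n\|_{L^1}\le\frac1n+\iint\big|({\rm Id}-P(\xi',\eta/n))\hat U(\xi')\big|\,|\hat\vartheta(\eta)|\dd\xi'\dd\eta\longrightarrow0
\]
by dominated convergence. Thus $u_n-U_n\to0$ uniformly.

We have $MU_n(x)\le C(1+|x'|)^{-2}$ everywhere, and $MU_n(x)\le Cn^{-2}$ for $|x''|\ge2n$. Here $C$ is independent of $n$. So for $0<\lambda<1$, $\rho=C'\lambda^{-1/2}$ and all large $n$,
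\[
\{Mu_n>\lambda\}\subset Z_n:=\{|x'|\le\rho,\ |x''|\le2n\}.
\]
Let $v_n$ be given by b). Then $w=u_n-v_n$ is $\A$-free and supported in $Z_n$. By \eqref{eq:flat}, $\ell\cdot\hat w$ vanishes on the line $\R e_1$, and hence $\int\ell\cdot w(x)\,h(x_1)\dd x=0$. It follows that
\[
\Big|\int_{Z_n}\ell\cdot u_n\,h(x_1)\dd x\Big|=\Big|\int_{Z_n}\ell\cdot v_n\,h(x_1)\dd x\Big|\le C\lambda\rho\,n^{N-2}.
\]
Dividing by $n^{N-2}$ and letting $n\to\infty$, we obtain
\[
\Big|\int_{\{|x'|\le\rho\}}\ell\cdot U(x')\,h(x_1)\dd x'\Big|\le C\lambda^{1/2}.
\]
As $\lambda\to0$, this contradicts \eqref{eq:I}.
\end{proof}

\subsection{Failure of (ZL)}
On suitably oscillating fields, the constraint \eqref{eq:badA} becomes a forced Schr\"odinger equation. A bounded force can produce a solution that is small in $L^2$ but has a high peak. This mechanism is related to the failure of $L^p$ bounds for the multiplier $(\tau-\xi^2+i)^{-1}$, found by \textsc{Kenig} and \textsc{Tomas} \cite{KT}. The $L^4$ estimate below is a classical counting argument going back to Zygmund.

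\begin{proof}[Proof of Theorem \ref{thm:fail}]
Let $\Box=\partial_1\partial_3-\partial_2^2$. Direct computation shows that
\[
\mathcal G\phi:=(\partial_2\partial_4\phi,\ -\partial_1\partial_4\phi,\ \Box\phi)
\]
is $\A$-free for every $\phi$, and that every $\A$-free field $v$ satisfies
\begin{equation}\label{eq:box}
\Box v^2=-\partial_1\partial_4v^3 .
\end{equation}
Below, $c$ and $C$ are absolute constants.

\emph{Step 1: The Schr\"odinger equation.} Let $S=i\partial_t-\partial_y^2$, acting on functions that are $2\pi$-periodic in $y$. The function
\[
W(y,t)=\sum_{|j|<n}(1-|j|/n)\,e^{i(jy+j^2t)}
\]
satisfies $SW=0$. At $t=0$ and $t=2\pi$ it is the Fej\'er kernel, so $|W|$ has mean $1$ in $y$ at these times. With respect to normalised measure on $(0,2\pi)^2$ we have $2n/3\le\|W\|_2^2\le n$. Also $\|W\|_4^4\le2\|W\|_2^4$, because $j_1+j_2$ and $j_1^2+j_2^2$ determine $\{j_1,j_2\}$. H\"older's inequality gives $\|W\|_1\ge\|W\|_2^3/\|W\|_4^2\ge\sqrt{n/3}$. Hence there is a complex-valued $F\in C_c^\infty((0,2\pi)^2)$ with $|F|\le1$ and $\Real\fint F\overline W\ge\sqrt n/2$.

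Extend $F$ periodically in $y$, and by $F(y,t)=-F(y,t-2\pi)$ for $2\pi<t<4\pi$. Let $\Phi$ solve $S\Phi=F$ with $\Phi(\cdot,0)=0$. The propagator of $S$ is unitary on $L^2$ and $2\pi$-periodic in time. By Duhamel's formula, $\|\Phi(\cdot,t)\|_{L^2}\le C$, and $\Phi$ vanishes for $t$ near $0$ and near $4\pi$.

Let $\omega\in C_c^\infty((0,2\pi),[0,1])$ increase from $0$ to $1$ near $t=0$, decrease from $1$ to $0$ near $t=2\pi$, and equal $1$ in between. We make the two transitions so short that $F=0$ and $\fint|W|\dd y\le2$ during them. Put $V=\omega(t)W$ for $0<t<4\pi$. Then $SV=i\omega'W$.

Extend $\Phi$ and $V$ to smooth functions with period $4\pi$ in $t$. Writing $\langle\cdot\rangle$ for the mean of a periodic function, we have
\begin{equation}\label{eq:means}
|S\Phi|\le1,\quad\langle|\Phi|^2\rangle\le C,\quad\langle|V|^2\rangle\le n,\quad\langle|SV|\rangle\le1,\quad\Real\langle S\Phi\,\overline V\rangle\ge\sqrt n/4 .
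\end{equation}

\emph{Step 2: Lifting to $\R^4$.} Let $\eps=n^{-1/4}$ and $\nu=1+\|\partial_y\Phi\|_{L^\infty}$. For $H=H(y,t)$ put
\[
\mathcal LH(x)=\Real\big[e^{i(\nu x_1+\eps x_4/\nu)}H(x_2,x_3/\nu)\big].
\]
Then
\[
\Box\mathcal LH=\mathcal L(SH),\qquad-\partial_1\partial_4\mathcal LH=\eps\,\mathcal LH,\qquad\partial_2\partial_4\mathcal LH=\tfrac\eps\nu\,\mathcal L(i\partial_yH).
\]
The functions $\mathcal L\Phi$ and $\mathcal LV$ are periodic with respect to a rectangular lattice, and $\langle\mathcal LH_1\,\mathcal LH_2\rangle=\frac12\Real\langle H_1\overline{H_2}\rangle$.

Fix a nonzero $\vartheta\in C_c^\infty((0,1)^4,[0,1])$, and for large $R$ put
\[
u_n=\mathcal G\big(R^{-2}\vartheta\,(\mathcal L\Phi)(R\,\cdot)\big),\qquad\Theta_n=R^{-2}\vartheta\,(\mathcal LV)(R\,\cdot),\qquad\zeta_n=-\eps^{-1}\partial_1\partial_4\Theta_n .
\]
Let $R\to\infty$ with $n$ fixed. All terms in which a derivative falls on $\vartheta$ tend to zero uniformly, and rescaled periodic functions converge weakly to their means. So by \eqref{eq:means} we can choose $R=R(n)$ such that
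\begin{gather*}
|u_n^3|\le2,\qquad\|(u_n^1,u_n^2)\|_{L^2}\le C\eps,\\
\|\Box\Theta_n\|_{L^1}\le C,\qquad\|\zeta_n\|_{L^2}\le C\sqrt n,\qquad\int u_n^3\zeta_n\ge c\sqrt n .
\end{gather*}
On $\{|u_n|>3\}$ we have $|u_n|\le2|(u_n^1,u_n^2)|$. This gives \eqref{eq:almost} with $L=3$.

\emph{Step 3: Conclusion.} Let $v_n$ be $\A$-free in $(0,1)^4$. Testing \eqref{eq:box} with $\Theta_n$ gives
\[
\Big|\int v_n^3\zeta_n\Big|=\eps^{-1}\Big|\int v_n^2\,\Box\Theta_n\Big|\le Cn^{1/4}\|v_n\|_{L^\infty}.
\]
By the Cauchy--Schwarz inequality,
\[
\|u_n^3-v_n^3\|_{L^2((0,1)^4)}\ge c-Cn^{-1/4}\|v_n\|_{L^\infty}.
\]
If $(v_n)$ is bounded in $L^\infty$, then $u_n^3-v_n^3$ is uniformly bounded and does not tend to zero in $L^2$. Hence it does not tend to zero in measure.
\end{proof}

\section{Applications}\label{sec:appl}

\begin{coro}\label{cor:seq}
Let $\A$ have constant rank and let $K$ be nonempty, compact and convex. If $u_n$ is $\A$-free on $\Omega$ and $\eps_n:=\int_\Omega\dist(u_n,K)\to0$, then there are $\A$-free fields $v_n$ with
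\[
\|\dist(v_n,K)\|_{L^\infty}+\|u_n-v_n\|_{L^1}+|\{u_n\ne v_n\}|\longrightarrow0 .
\]
In particular, $\A$ has property (ZL).
\end{coro}

\begin{proof}
Apply Theorem \ref{thm:main} with $\delta_n=(\eps_n+1/n)^{1/(N+2)}$.
\end{proof}

From now on, as in \cite{FM,Sch}, let $\A$ be of first order and of constant rank.

\subsection{$\A$-quasiconvex hulls of compact sets}
For a continuous function $F$ on $\R^d$, let $\mathcal Q_\A F(z)$ be the infimum of $\int_{T_N}F(u)$ over all smooth $\A$-free fields $u$ with mean $z$. The function $F$ is called $\A$-quasiconvex if $\mathcal Q_\A F=F$. For a nonempty compact set $K$ and $1\le p<\infty$ put
\begin{align*}
K^{(p)}&=\{z:\mathcal Q_\A\dist^p(\cdot,K)(z)=0\},\\
K^{(\infty)}&=\{z:F(z)\le\max\nolimits_KF\text{ for all continuous $\A$-quasiconvex }F\}.
\end{align*}

\begin{coro}
We have $K^{(p)}=K^{(\infty)}$ for all $1\le p<\infty$.
\end{coro}

\begin{proof}
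We follow the argument of \cite{Sch}. The function $\mathcal Q_\A\dist^p(\cdot,K)$ vanishes on $K$. It is continuous, since its $p$-th root is $1$-Lipschitz, and it is $\A$-quasiconvex by \cite{FM}. Together with H\"older's inequality, this gives $K^{(\infty)}\subset K^{(p)}\subset K^{(1)}$.

Let $z\in K^{(1)}$, and take $\A$-free fields $u_n$ with mean $z$ and $\int\dist(u_n,K)\to0$. Corollary \ref{cor:seq}, applied to $\conv K$, gives uniformly bounded $\A$-free fields $v_n$ with means $z_n\to z$ and $\int\dist(v_n,K)\to0$. If $F$ is continuous and $\A$-quasiconvex, mollification of $v_n$ shows that $F(z_n)\le\int F(v_n)$. Letting $n\to\infty$ gives $F(z)\le\max_KF$.
\end{proof}

\subsection{$\A$-$\infty$-Young measures}
In \cite{Sch}, the Young measures generated by uniformly bounded $\A$-free sequences on $T_N$ are classified under hypothesis (ZL). They are the weak$*$ measurable families of probability measures $\nu_x$ that are supported in a common compact set, have an $\A$-free barycentre, and satisfy Jensen's inequality for all continuous $\A$-quasiconvex functions. By Corollary \ref{cor:seq}, this classification holds for every first order operator of constant rank.

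The generating sequence can also be improved. Suppose that such a measure is supported in a compact convex set $K$. Any uniformly bounded generating sequence satisfies $\int\dist(u_n,K)\to0$. The fields $v_n$ from Corollary \ref{cor:seq} then generate the same measure, and $\dist(v_n,K)\to0$ uniformly. For gradients this is due to M\"uller \cite{Mul}.

\end{document}
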